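\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbD}{\mathbb{D}}
\newcommand{\mch}{\mathcal{H}}
\newcommand{\mcm}{\mathcal{M}}
\newcommand{\mcp}{\mathcal{P}}
\newcommand{\Sq}{\mathfrak{S}_q}
\newcommand{\barc}{\overline{\bbC}}
\newcommand{\barg}{\overline{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dtpi}{\frac{d\theta}{2\pi}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Gr}{\operatorname{Gram}}

\begin{document}

\title[A Killip--Simon Theorem in the Plane]{A Killip--Simon Theorem for Orthogonal Polynomials in the Complex Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
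Let $G$ be a region bounded by a $C^2$ Jordan curve and let $T$ be the Toeplitz matrix whose symbol is the conformal map onto the exterior of $G$. We determine all compactly supported measures in the plane whose Hessenberg matrix differs from $T$ by a Hilbert--Schmidt operator, and more generally by an operator of Schatten class $\Sq$, $1<q<\infty$. The answer consists of a Lieb--Thirring condition on the mass outside $G$ and a Szeg\H{o} condition in which the logarithm of the Christoffel function is integrated over $G$. For measures on the unit circle and $q=2$ this is the Szeg\H{o}--Verblunsky theorem. We deduce ratio asymptotics with an $\ell^q$ error, and we prove a similar characterization for smooth lemniscates, which may be disconnected.
\end{abstract}

\maketitle

{\footnotesize\noindent\textbf{Keywords:} Orthogonal polynomials, Hessenberg matrix, Szeg\H{o}'s theorem, Killip--Simon theorem, Ratio asymptotics

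\vspace{2mm}

\noindent\textbf{Mathematics Subject Classification:} 42C05, 47B10, 47B35\par}

\section{Introduction}\label{intro}

Let $\mu$ be a finite positive measure whose support is a compact and infinite subset of $\bbC$. We write $p_n(z)=\kappa_nz^n+\cdots$, with $\kappa_n>0$, for its orthonormal polynomials, $\mcp_n$ for the polynomials of degree at most $n$, and $\mch=\mch(\mu)$ for the closure of all polynomials in $L^2(\mu)$. Multiplication by $z$ maps $\mch$ into itself. In the basis $\{p_n\}_{n\geq0}$ it is given by the \textit{Hessenberg matrix}
\[
M_{jk}=\int zp_k(z)\overline{p_j(z)}\,d\mu(z),\qquad j,k\geq0,
\]
which satisfies $M_{k+1,k}=\kappa_k/\kappa_{k+1}$ and $M_{jk}=0$ for $j>k+1$. We also need the kernels $K_n(t,z)=\sum_{j\leq n}p_j(t)\overline{p_j(z)}$, their diagonal values $K_n(z)=K_n(z,z)$, and the \textit{Christoffel function}
\[
\lambda(z;\mu)=\inf\left\{\|h\|^2_{L^2(\mu)}:h\mbox{ a polynomial with }h(z)=1\right\}.
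\]
The last definition makes sense for any compactly supported measure. We put $K(z)=K(z;\mu)=1/\lambda(z;\mu)$, so that $K_n(z)$ increases to $K(z)\leq\infty$.

The matrix $M$ is the planar substitute for the recursion coefficients. Two central theorems of the classical theory describe exactly when it is a Hilbert--Schmidt perturbation of a constant coefficient model. If $\mu$ lives on the unit circle and has Verblunsky coefficients $\alpha_n$, then $\|zp_n-p_{n+1}\|^2=2-2\sqrt{1-|\alpha_n|^2}$. The Szeg\H{o}--Verblunsky theorem \cite{OPUC1} therefore says that $M$ differs from the shift $S:p_n\mapsto p_{n+1}$ by a Hilbert--Schmidt operator if and only if $\log\mu'$ is integrable. If $\mu$ lives on the real line, Killip and Simon \cite{KS} proved that $M$ differs from $S+S^*$ by a Hilbert--Schmidt operator if and only if $\sqrt{4-x^2}\log\mu'(x)$ is integrable on $[-2,2]$ and the rest of the support consists of points $x_j$ with $\sum(|x_j|-2)^{3/2}<\infty$. This was extended to periodic backgrounds in \cite{DKS} and to all finite unions of intervals in \cite{Yud}. Our main goal is a theorem of this kind for measures in the plane.

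Let $G$ be the interior of a $C^2$ Jordan curve $\Gamma$, and put $\Omega=\barc\setminus\barg$ and $\delta(z)=\dist(z,\Gamma)$. Let
\[
\psi(w)=b_{-1}w+b_0+\frac{b_1}{w}+\frac{b_2}{w^2}+\cdots,\qquad b_{-1}>0,
\]
map $\{|w|>1\}$ conformally onto $\Omega$, and let $\varphi$ be its inverse. The model is the Toeplitz matrix $T_{jk}=b_{k-j}$, where $b_i=0$ for $i<-1$. For the unit disk, $T=S$. Write $\Sq$ for the class of operators with singular values in $\ell^q$, and $\mu_0$ for the restriction of $\mu$ to $\barg$. In Theorem \ref{main} we prove that, for $1<q<\infty$ and with no further assumption on $\mu$, one has $M-T\in\Sq$ \textit{if and only if}
\begin{align}\label{LT}
\supp(\mu)\setminus\barg\ \mbox{ is an at most countable set $\{z_j\}$ with }\ \sum_j\delta(z_j)^q<\infty
\end{align}
and
\begin{align}\label{Sz}
\int_G\log\lambda(z;\mu_0)\,\delta(z)^{q-2}\,dA(z)>-\infty.
\end{align}
Here $dA$ is area measure. For $q=2$ the statement is that
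\[
\sum_{n=0}^\infty\Big\|zp_n-\sum_{j=-1}^nb_jp_{n-j}\Big\|^2_{L^2(\mu)}<\infty
\]
exactly when (\ref{LT}) holds and $\log\lambda(\cdot;\mu_0)$ is area integrable on $G$.

When $\mu(G)=0$, condition (\ref{Sz}) is the usual Szeg\H{o} condition on $\Gamma$, whatever the value of $q$ (Corollary \ref{curve}). In the plane, however, mass inside $G$ can take the place of mass on $\Gamma$, and then the exponents are all different. For example, $\exp(-\delta^{-\gamma})\,dA$ satisfies (\ref{Sz}) precisely when $q>1+\gamma$.

Earlier work in the plane has mostly concerned convergence along the diagonals of $M$. Simanek \cite{SimHess} showed that this is essentially equivalent to \textit{ratio asymptotics}, and that the diagonals converge to those of $T$ when $p_n/p_{n-1}\rightarrow\varphi$ near infinity. This convergence follows from the strong asymptotics known for Szeg\H{o} weights on curves \cite{Widom}, for Szeg\H{o} measures on the circle with exterior masses obeying the Blaschke condition \cite{NVY}, for measures with an approximate product structure \cite{SimBlob}, and for sufficiently smooth area weights (see \cite{Hubner} and its references). For area measure, rates of convergence were found by Saff and Stylianopoulos \cite{SaffStyl}; see also \cite{BeckStyl}. In \cite{EGST}, the property that $M$ is a compact perturbation of a Toeplitz matrix appears as a hypothesis. We do not know of an earlier characterization of $M-T\in\Sq$ for measures that are not carried by a line or a circle, even when $G$ is the disk.

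Our starting point is Simanek's paper \cite{SimRat}. There it is shown that if $\mu$ is regular on the closed unit disk, then $\|zp_{n-1}-p_n\|\rightarrow0$ along a sequence of density one. This is turned into ratio asymptotics by an identity of Saff \cite{Saff}:
\begin{align}\label{saff}
h(z)\int\frac{\overline{p_n(t)}}{z-t}\,d\mu(t)=\int\frac{h(t)\overline{p_n(t)}}{z-t}\,d\mu(t),\qquad h\in\mcp_n,\quad z\notin\supp(\mu).
\end{align}
The identity holds because $(h(t)-h(z))/(t-z)$ has lower degree than $h$. In \cite{Saff,SimRat} the point $z$ lies outside the support. We will perform the same division with $z$ \textit{inside} $G$. It shows that multiplication by $1/(t-z)$ lowers degrees, apart from a remainder that comes from the rank one map $h\mapsto h(z)$. That map has norm $\sqrt{K(z)}$, which can be exponentially large near $\Gamma$. The main idea is to exchange it for a map of bounded norm whose rank is about $\log K(z)$. This is the source of the logarithm in (\ref{Sz}), and it replaces the sum rules of \cite{KS}.

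The curves in this paper are closed and smooth. We do not treat corners or arcs, so Theorem \ref{main} is a counterpart of the theorem in \cite{KS} and does not contain it.

Section \ref{key} contains the division argument, which involves no geometry. In Section \ref{regions} we prove the main theorem and make (\ref{Sz}) explicit in several cases. In Section \ref{ratio} we deduce ratio asymptotics with an $\ell^q$ error, also inside the convex hull of the support. Section \ref{lemn} treats lemniscates, and Section \ref{stabl} treats perturbations of the measure.

\section{The Key Estimate}\label{key}

In this section $\mu$ is a probability measure, so that $K\geq K_0=1$, and $C$ denotes absolute constants. We write $s_1(X)\geq s_2(X)\geq\cdots$ for the singular values of $X$ and $\|X\|_q$ for its norm in $\Sq$; see \cite{Trace} for the standard properties of these classes. A norm without a subscript is a Hilbert space norm or an operator norm.

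For a Borel function $f$ that is bounded on $\supp(\mu)$, let $\mcm_f:\mch\rightarrow L^2(\mu)$ be multiplication by $f$. Operators on $\mch$ will also be regarded as operators into $L^2(\mu)$, so that $\mcm_z=M$. A bounded operator $U$ on $\mch$ \textit{lowers degrees} if $Up_n\in\mcp_{n-1}$ for every $n$, where $\mcp_{-1}=\{0\}$. If $\Delta$ is an open disk, then $c\Delta$ is the concentric disk with $c$ times the radius, and
\[
\ell(\Delta)=2+\sup_{4\Delta}\log K.
\]
We begin with a standard use of the Schwarz lemma.

\begin{lemma}\label{local}
If $\ell=\ell(\Delta)$ is finite, then $\|\mcm_{\one_{2\Delta}}\|_q^q\leq C\ell$ for every $q\geq1$. In particular,
\[
\int_{2\Delta}K\,d\mu=\|\mcm_{\one_{2\Delta}}\|_2^2\leq C\ell.
\]
\end{lemma}

\begin{proof}
Every polynomial $h$ satisfies $|h|\leq e^{\ell/2}\|h\|$ on $4\Delta$. If $h$ vanishes to order $k$ at the center, it follows that $|h|\leq2^{-k}e^{\ell/2}\|h\|$ on $2\Delta$. The closure of these polynomials has codimension at most $k$ in $\mch$. Hence $s_{k+1}(\mcm_{\one_{2\Delta}})\leq\min\{1,2^{-k}e^{\ell/2}\}$, and we sum over $k$.
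\end{proof}

The next lemma provides the substitute for the map $h\mapsto h(z)$.

\begin{lemma}\label{blocks}
For each $z$ with $K(z)<\infty$ there is an operator $B_z$ on $\mch$, whose range consists of polynomials and whose matrix entries are Borel functions of $z$, such that
\begin{enumerate}
\item if $h\in\mcp_n$, then $B_zh\in\mcp_n$ and $(B_zh)(z)=h(z)$,
\item $\|B_z\|\leq4$, and the rank of $B_z$ is at most $1+\log_2K(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $n_0=0$ and let $n_{i+1}$ be the least $n$ with $K_n(z)>2K_{n_i}(z)$. If there is no such $n$, put $n_{i+1}=\infty$ and stop. Since $K_{n_i}(z)\geq2^i$, this divides the non-negative integers into at most $1+\log_2K(z)$ blocks $I_i=[n_i,n_{i+1})$. Define
\[
B_zp_n=p_n(z)\frac{K_{n_i}(\cdot,z)}{K_{n_i}(z)},\qquad n\in I_i.
\]
Only the bound on the norm needs proof. The unit vectors $e_i=K_{n_i}(\cdot,z)/\sqrt{K_{n_i}(z)}$ satisfy
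\[
\langle e_i,e_j\rangle=\left(K_{n_i}(z)/K_{n_j}(z)\right)^{1/2}\leq2^{-(j-i)/2},\qquad i\leq j,
\]
so their Gram matrix has norm at most $\sum_{j\in\bbZ}2^{-|j|/2}<6$. If $h=\sum c_np_n$, then $B_zh=\sum\gamma_ie_i$, where
\[
|\gamma_i|^2=\frac{1}{K_{n_i}(z)}\Big|\sum_{n\in I_i}c_np_n(z)\Big|^2\leq2\sum_{n\in I_i}|c_n|^2.
\]
Therefore $\|B_zh\|^2\leq12\|h\|^2$.
\end{proof}

We can now show that multiplication by a Cauchy transform lowers degrees up to an error controlled by $\log K$.

\begin{theorem}\label{keythm}
Let $\Delta$ be a disk of radius $r$ with $\ell=\ell(\Delta)<\infty$. Let $g$ be a Borel function with $|g|\leq1$ and put
\[
f(t)=\int_\Delta\frac{g(z)}{t-z}\,dA(z).
\]
There is an operator $U$ that lowers degrees and satisfies
\[
\|\mcm_f-U\|_q\leq Cr\,\ell^{1/q}\sqrt{\log\ell},\qquad1\leq q<\infty.
\]
\end{theorem}

\noindent\textit{Remark.} The disk $\Delta$ may lie in the support of $\mu$, in which case the functions $1/(t-z)$ need not belong to $L^2(\mu)$. This accounts for the factor $\sqrt{\log\ell}$.

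\begin{proof}
For $h\in\mcp_n$ define
\[
(Uh)(t)=\int_\Delta g(z)\frac{h(t)-(B_zh)(t)}{t-z}\,dA(z).
\]
By Lemma \ref{blocks}, the integrand is an element of $\mcp_{n-1}$ whose coefficients are bounded Borel functions of $z$. Hence $Uh\in\mcp_{n-1}$. The difference $Y=\mcm_f-U$ is given on polynomials by
\begin{align}\label{Ydef}
(Yh)(t)=\int_\Delta\frac{g(z)(B_zh)(t)}{t-z}\,dA(z).
\end{align}

We first bound the operator norm of $Y$. Put $\epsilon=r/\sqrt{\ell}$ and write $Y=Y'+Y''$, where $Y'$ is the part of (\ref{Ydef}) with $|t-z|\geq\epsilon$. For every $t$,
\[
\int_{\Delta\cap\{|t-z|\geq\epsilon\}}\frac{dA(z)}{|t-z|^2}\leq2\pi\log\frac{r}{\epsilon}+\pi\leq C\log\ell.
\]
The Schwarz inequality then gives
\[
\|Y'h\|^2\leq C\log\ell\int_\Delta\|B_zh\|^2\,dA(z)\leq Cr^2(\log\ell)\|h\|^2.
\]
The function $Y''h$ vanishes outside $2\Delta$. Since $|(B_zh)(t)|\leq4\sqrt{K(t)}\|h\|$, we have $|(Y''h)(t)|\leq8\pi\epsilon\sqrt{K(t)}\|h\|$, and Lemma \ref{local} gives $\|Y''h\|^2\leq C\epsilon^2\ell\|h\|^2=Cr^2\|h\|^2$. Also $|f|\leq2\pi r$. Thus $Y$ and $U$ both extend to $\mch$, with norms at most $Cr\sqrt{\log\ell}$.

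Now we split $Y$ according to the position of $t$. On the one hand,
\[
\one_{2\Delta}Y=f\mcm_{\one_{2\Delta}}-\mcm_{\one_{2\Delta}}U,
\]
so $\|\one_{2\Delta}Y\|_q\leq Cr\ell^{1/q}\sqrt{\log\ell}$ by Lemma \ref{local}. On the other hand, (\ref{Ydef}) expresses $\one_{\bbC\setminus2\Delta}Y$ as a weak integral over $\Delta$ of operators of norm at most $4/r$ and rank at most $C\ell$. Its norm in $\Sq$ is therefore at most $Cr\ell^{1/q}$.
\end{proof}

\section{Application: Measures on and near a Jordan Region}\label{regions}

From now on $1<q<\infty$ is fixed, and $X\equiv Y$ means $X-Y\in\Sq$. Constants may depend on $G$, $\mu$ and $q$. Here is our main result.

\begin{theorem}\label{main}
Let $G$ be the interior of a $C^2$ Jordan curve and let $\mu$ be a finite positive measure with compact and infinite support in $\bbC$. Then $M-T\in\Sq$ if and only if (\ref{LT}) and (\ref{Sz}) hold.
\end{theorem}

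\noindent\textit{Remark 1.} The function $\lambda$ is bounded above and $\delta^{q-2}$ is integrable on $G$, so the integral in (\ref{Sz}) is well defined. Multiplying $\mu$ by a constant changes neither $M$ nor the two conditions. In the proofs we take $\mu$ to be a probability measure.

\vspace{2mm}

\noindent\textit{Remark 2.} The theorem is false for $q=1$. For normalized arc length on the unit circle we have $M=T$ and $\lambda(z)=1-|z|^2$, and the integral diverges.

\vspace{2mm}

Let $\chi$ be a conformal map of $G$ onto the unit disk $\bbD$. By the Kellogg--Warschawski theorem \cite[Section 3.3]{Pomm}, the derivatives of $\chi$, $\varphi$ and $\psi$ extend to the boundary without zeros and are H\"older continuous of every order $\alpha<1$. In particular, $1-|\chi|$ is comparable to $\delta$ on $G$, and $|\varphi|-1$ is comparable to $\delta$ on bounded subsets of $\Omega$. We will also use the following facts.
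\begin{itemize}
\item[(A)] A function of class $C^{1,\alpha}$ on $\barg$ or on $\bbC\setminus G$ extends to a function of the same class on $\bbC$. If the original function is analytic, the extension $f$ satisfies $|\bar\partial f|\leq C\delta^\alpha$, because $\bar\partial f$ is H\"older continuous and vanishes on $\Gamma$.
\item[(B)] (Macaev's theorem \cite[Chapter III]{GK}.) If a matrix belongs to $\Sq$, then so does the part of it on and above any fixed diagonal.
\item[(C)] If $\{e_n\}$ and $\{e_n'\}$ are orthonormal, then $\sum|\langle Xe_n,e_n'\rangle|^q\leq\|X\|_q^q$.
\end{itemize}
Using extensions as in (A) to study functions of operators is an idea of Dyn'kin \cite{Dyn}.

Let $W:L^2(\partial\bbD,\dtpi)\rightarrow L^2(\mu)$ be the partial isometry with $Ww^n=p_n$ for $n\geq0$ and $Ww^n=0$ for $n<0$. A function written to the left or right of $W$ stands for multiplication by that function on the appropriate space. Put
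\[
E=zW-W\psi.
\]
On the span of $\{w^n\}_{n\geq0}$ this operator has matrix $M-T$, and $Ew^n=0$ for $n\leq-2$. Hence
\begin{align}\label{Eiff}
M-T\in\Sq\quad\Longleftrightarrow\quad E\in\Sq.
\end{align}

For later use, in Lemmas \ref{triang} and \ref{split} we allow $G$ to be a finite union of $C^2$ Jordan regions $G_i$ with disjoint closures. As before, $\Gamma=\partial G$ and $\Omega=\barc\setminus\barg$.

\subsection{Sufficiency.}\label{suff}

Fix a Borel map $\eta:\bbC\rightarrow\Gamma$ with $|\eta(z)-z|=\delta(z)$.

\begin{lemma}\label{triang}
Assume (\ref{LT}) and (\ref{Sz}).
\begin{enumerate}
\item $\mcm_\delta\in\Sq$. Consequently $\mcm_f\equiv\mcm_{f\circ\eta}$ for every locally Lipschitz function $f$ on $\bbC$.
\item Let $f$ be analytic in $\Omega$ with $f(\infty)=0$, and of class $C^{1,\alpha}$ up to $\Gamma$ for every $\alpha<1$. Then $\mcm_{f\circ\eta}\equiv U$ for some $U$ that lowers degrees.
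\end{enumerate}
\end{lemma}

\begin{proof}
Take a Whitney cover of $G$ by disks $\Delta_i$, with centers $\zeta_i$ and radii $r_i=\delta(\zeta_i)/10$, such that the disks $8\Delta_i$ have bounded overlap. Partition $G$ into Borel sets $\Delta_i'\subseteq\Delta_i$ and put $\ell_i=\ell(\Delta_i)$. The functions $\log K_n$ are non-negative and subharmonic, and they increase to $\log K$. Hence
\[
\ell_i\leq Cr_i^{-2}\int_{8\Delta_i}(1+\log K)\,dA.
\]
Since $K(z;\mu)\leq K(z;\mu_0)$ and $\delta$ is comparable to $r_i$ on $8\Delta_i$, condition (\ref{Sz}) gives the first of the two bounds
\begin{align}\label{sums}
\sum_ir_i^q\ell_i<\infty,\qquad\sum_ir_i^s<\infty\quad\mbox{for every }s>1.
\end{align}
The second holds because $\delta^{s-2}$ is integrable on $G$.

(1) For $x>0$, write $\delta=\delta\one_{\{\delta\leq x\}}+\delta\one_{\{\delta>x\}}$. The first term gives an operator of norm at most $x$. We bound the trace norm of the second by using Lemma \ref{local} on each $\Delta_i'$, where $\delta\leq11r_i$, and by noting that each $z_j$ contributes an operator of rank one and norm at most $\delta(z_j)$. This shows that $\mcm_\delta$ is compact and
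\[
\sum_k\big(s_k(\mcm_\delta)-x\big)_+\leq C\sum_{11r_i>x}r_i\ell_i+\sum_{\delta(z_j)>x}\delta(z_j).
\]
Multiply by $x^{q-2}$ and integrate over $(0,\infty)$ to obtain
\[
\|\mcm_\delta\|_q^q\leq C\sum_ir_i^q\ell_i+C\sum_j\delta(z_j)^q<\infty.
\]
The second assertion follows because $|f-f\circ\eta|\leq C\delta$ on $\supp(\mu)$.

(2) Choose $1-1/q<\beta<\alpha<1$ and extend $f$ as in (A). By the Cauchy--Pompeiu formula,
\[
f=\sum_if_i,\qquad f_i(t)=\frac{1}{\pi}\int_{\Delta_i'}\frac{\bar\partial f(z)}{t-z}\,dA(z).
\]
The series converges uniformly since $|f_i|\leq Cr_i^{1+\alpha}$. Theorem \ref{keythm} provides operators $U_i$ that lower degrees and satisfy
\[
\|\mcm_{f_i}-U_i\|_q\leq Cr_i^{1+\alpha}\ell_i^{1/q}\sqrt{\log\ell_i}\leq Cr_i^{\beta}\,(r_i^q\ell_i)^{1/q},
\]
where we used $\ell_i\leq Cr_i^{-q}$. As $\beta q/(q-1)>1$, these bounds are summable by H\"older's inequality and (\ref{sums}). Hence $U=\sum U_i$ converges in norm, lowers degrees, and satisfies $U\equiv\mcm_f\equiv\mcm_{f\circ\eta}$.
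\end{proof}

\begin{proof}[Proof of sufficiency in Theorem \ref{main}]
Put $u=\varphi\circ\eta$, so that $|u|=1$ everywhere. We first show that $\mcm_u\equiv S$. Write
\begin{align}\label{phisplit}
\varphi(z)=\frac{z-b_0}{b_{-1}}+\varphi_0(z),\qquad\varphi_0(\infty)=0.
\end{align}
Lemma \ref{triang}, applied to $1/\varphi$ and to $\varphi_0$, gives operators $U_1$ and $U_2$ that lower degrees and satisfy
\[
\mcm_{\bar u}\equiv U_1,\qquad\mcm_u\equiv H:=\frac{M-b_0}{b_{-1}}+U_2.
\]
The compressions of $\mcm_u$ and $\mcm_{\bar u}$ to $\mch$ are adjoint to each other, so $H\equiv U_1^*$. The matrix of $U_1^*$ vanishes on and above the main diagonal. By (B), the part of $H$ on and above that diagonal belongs to $\Sq$. The part of $H$ below it is $SD$, where $D$ is diagonal with the positive entries $M_{n+1,n}/b_{-1}$. Thus $\mcm_u\equiv SD$. Since $\mcm_u$ is an isometry, $D^2\equiv1$. Multiplying $D^2-1$ by $(D+1)^{-1}$ gives $D\equiv1$, and so $\mcm_u\equiv S$.

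It follows that $uW\equiv Ww$. Multiplication by $u$ and by $w$ are unitary operators, so by telescoping
\[
\|u^kW-Ww^k\|_q\leq|k|\,\|uW-Ww\|_q,\qquad k\in\bbZ.
\]
Let $f\in C^2(\bbC)$. On the unit circle, $f\circ\psi=\sum c_kw^k$ has a derivative that is H\"older continuous of order greater than $1/2$, so $\sum|kc_k|<\infty$ by Bernstein's theorem. Moreover $\sum c_ku^k=f\circ\psi\circ u=f\circ\eta$. Therefore $(f\circ\eta)W\equiv W(f\circ\psi)$, and Lemma \ref{triang}(1) gives
\begin{align}\label{intertwine}
fW\equiv W(f\circ\psi),\qquad f\in C^2(\bbC).
\end{align}
Take $f(z)=z$ and use (\ref{Eiff}).
\end{proof}

\subsection{Necessity.}\label{nec}

We need three lemmas. The first separates the exterior mass from the rest and shows that $K$ is finite in $G$.

\begin{lemma}\label{split}
Suppose that $M-z$ is Fredholm for every $z\in\bbC\setminus\Gamma$ and has index $-1$ for $z\in G$. Then $\supp(\mu)\setminus\barg$ is a set $\{z_j\}$ that can accumulate only on $\Gamma$, and
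\begin{align}\label{directsum}
\mch=L^2(\mu|_\Omega)\oplus\bigoplus_i\mch(\mu|_{\barg_i}).
\end{align}
If $z\in G_i$, then $M-z$ is injective and $K(z;\mu|_{\barg_i})<\infty$.
\end{lemma}

\begin{proof}
The set $\Omega\setminus\{\infty\}$ is connected and $M-z$ is invertible for large $z$. By the analytic Fredholm theorem, the spectrum of $M$ has no accumulation point in $\Omega$. If $M-z$ is invertible, then
\[
\int|t-z|^{-2k}d\mu(t)=\|(M-z)^{-k}1\|^2\leq\|(M-z)^{-1}\|^{2k}
\]
for every $k$, so $z\notin\supp(\mu)$. This proves the first claim. The compact set $\barg\cup\{z_j\}$ has connected complement. By Runge's theorem, the indicator functions of each $\{z_j\}$ and each $\barg_i$ are uniform limits of polynomials on it, and (\ref{directsum}) follows.

A vector $y$ lies in $\ker(M-z)^*$ if and only if $\langle h,y\rangle=h(z)\langle1,y\rangle$ for all polynomials $h$. Hence, for any measure, this kernel has dimension at most one, and it is non-trivial exactly when $K(z)<\infty$. For $z\in G_i$ the index is $-1$, so $M-z$ is injective and $\ker(M-z)^*\neq\{0\}$. By Runge's theorem again, $M-z$ is invertible on the complement of $\mch(\mu|_{\barg_i})$ in (\ref{directsum}). The kernel therefore lies in $\mch(\mu|_{\barg_i})$, which proves the last claim.
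\end{proof}

The second lemma is the main step. It turns the finiteness of $K$ into the integrability of $\log K$.

\begin{lemma}\label{mahler}
Let $G$ be a $C^2$ Jordan region and let $\nu$ be a measure on $\barg$, of mass at most one, with $K(z;\nu)<\infty$ for all $z\in G$. Let $Z$ be multiplication by $\chi$ on $\mch(\nu)$. If $Z$ is injective and $1-Z^*Z\in\Sq$, then
\[
\int_G\log K(z;\nu)\,\delta(z)^{q-2}\,dA(z)<\infty.
\]
\end{lemma}

\begin{proof}
By Walsh's theorem, every function that is continuous on $\barg$ and analytic in $G$ is a uniform limit of polynomials. So $Z$ maps $\mch(\nu)$ into itself, and if $\chi_*\nu$ is the image of $\nu$ under $\chi$, then
\begin{align}\label{invar}
K(z;\nu)=K(\chi(z);\chi_*\nu),\qquad z\in G.
\end{align}
We may therefore assume that $G=\bbD$ and $\chi(z)=z$. In this proof $K$ and all norms refer to $\nu$. Let $s_1\geq s_2\geq\cdots\geq0$ be the singular values of the positive operator $1-Z^*Z$. Since $Z$ is injective, $s_1<1$.

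\vspace{2mm}

\noindent\textit{Step 1.} We claim that for every polynomial $h\neq0$ and every $0<\rho<1$,
\begin{align}\label{single}
\int_0^{2\pi}\log|h(\rho e^{i\theta})|^2\dtpi\leq\log\|h\|^2+L(\rho),
\end{align}
where
\[
L(\rho)=\log K(0)+\sum_j\log^+\frac{\rho^2}{1-s_j}.
\]
Write $h=g\prod_{i=1}^k(z-\zeta_i)$, where the $\zeta_i$ are the zeros of $h$ in $\{|z|<\rho\}$. By Jensen's formula, the left side of (\ref{single}) equals $\log(\rho^{2k}|g(0)|^2)$. Let $V$ be the span of $g,zg,\ldots,z^{k-1}g$. Computing the Gram determinant of $g,zg,\ldots,z^kg$ in two ways gives
\[
\Gr(g,\ldots,z^{k-1}g)\dist(z^kg,V)^2=\Gr(zg,\ldots,z^kg)\dist(g,zV)^2.
\]
The quotient of the second Gram determinant by the first is the determinant of the compression of $Z^*Z$ to $V$. By the min-max principle, it is at least $\prod_{j\leq k}(1-s_j)$. Elements of $zV$ vanish at $0$, so $\dist(g,zV)^2\geq|g(0)|^2/K(0)$. Finally $h\in z^kg+V$, so
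\[
\|h\|^2\geq\dist(z^kg,V)^2\geq\frac{|g(0)|^2}{K(0)}\prod_{j=1}^k(1-s_j).
\]
This implies (\ref{single}).

\vspace{2mm}

\noindent\textit{Step 2.} Since $K$ is finite on $\bbD$, evaluation at each $z\in\bbD$ extends to a bounded functional $h\mapsto h(z)=\langle h,k_z\rangle$ on $\mch(\nu)$. We claim that for unit vectors $h_0,\ldots,h_m\in\mch(\nu)$,
\begin{align}\label{several}
\int_0^{2\pi}\log\Big(1+\sum_{j=0}^m|h_j(\rho e^{i\theta})|^2\Big)\dtpi\leq1+\log(m+2)+L(\rho).
\end{align}
By Fatou's lemma we may assume that the $h_j$ are polynomials. Put $h_{m+1}=1$ and apply (\ref{single}) to $h=\sum_{j=0}^{m+1}\xi_jh_j$, where the $\xi_j$ are independent standard complex Gaussian variables. The expectation of $\log|h(z)|^2$ is $\log\sum_j|h_j(z)|^2$ minus Euler's constant. The expectation of $\log\|h\|^2$ is at most $\log(m+2)$, by Jensen's inequality. This gives (\ref{several}).

\vspace{2mm}

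\noindent\textit{Step 3.} The operator $Z$ is bounded below and has a one-dimensional cokernel. By the polar decomposition, the non-zero eigenvalues of the compact operator $1-ZZ^*$ are $1$ and the non-zero $s_j$. Put $x=1-\rho^2$ and let $h_0,\ldots,h_m$ be orthonormal eigenvectors for all the eigenvalues that exceed $x/2$. Note that $m\leq Cx^{-q}$. For $|z|=\rho$ we have $Z^*k_z=\bar zk_z$ and $\|k_z\|^2=K(z)$, so
\[
xK(z)=\langle(1-ZZ^*)k_z,k_z\rangle\leq\sum_{j=0}^m|h_j(z)|^2+\frac{x}{2}K(z).
\]
Hence $K(z)\leq(2/x)\sum_j|h_j(z)|^2$. The $j$th term of the sum in $L(\rho)$ vanishes unless $s_j>x$, and it never exceeds $s_j/(1-s_1)$. So (\ref{several}) yields
\[
\int_0^{2\pi}\log K(\rho e^{i\theta})\dtpi\leq C\Big(1+\log\frac1x+\sum_{s_j>x}s_j\Big).
\]
Multiply by $x^{q-2}$ and integrate over $0<x<1$. The result is at most $C(1+\sum s_j^q)$, which is finite.
\end{proof}

The third lemma is a routine estimate from the theory of double operator integrals (see \cite{BS}).

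\begin{lemma}\label{doi}
Let $A$ and $B$ be normal operators with spectra in a compact set $F$, and let $X$ be a bounded operator with $AX\equiv XB$. Suppose that $f\in C^1(\bbC)$ vanishes at infinity, that $\bar\partial f$ has compact support, and that $|\bar\partial f(z)|\leq C\dist(z,F)^\alpha$ for some $\alpha>0$. Then $f(A)X\equiv Xf(B)$.
\end{lemma}

\begin{proof}
Put $g=\bar\partial f/\pi$. By hypothesis, $C_0=\sup_{t\in F}\int_{\bbC\setminus F}|g(z)||t-z|^{-2}dA(z)$ is finite. The spectral theorem gives $\int_{\bbC\setminus F}|g(z)|\,\|(A-z)^{-1}y\|^2dA(z)\leq C_0\|y\|^2$, and the same holds for $B$ and for the adjoints of the resolvents. By the Schwarz inequality, the weak integral
\[
\Lambda(Y)=\int_{\bbC\setminus F}g(z)(A-z)^{-1}Y(B-z)^{-1}\,dA(z)
\]
satisfies $\|\Lambda(Y)\|\leq C_0\|Y\|$. In the same way $\|\Lambda(Y)\|_1\leq C_0\|Y\|_1$ when $Y$ has rank one, and hence for all $Y$ of trace class. By interpolation, $\Lambda$ maps $\Sq$ into itself. The Cauchy--Pompeiu formula gives $f(A)X-Xf(B)=-\Lambda(AX-XB)$.
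\end{proof}

\begin{proof}[Proof of necessity in Theorem \ref{main}]
By the index theorem for Toeplitz operators, $T-z$ is Fredholm for $z\notin\Gamma$ and has index $-1$ for $z\in G$. The same is true of $M-z$, so Lemma \ref{split} applies. Put $W_0=\one_{\barg}W$ and $W_1=\one_\Omega W$, regarded as maps into $L^2(\mu_0)$ and $L^2(\mu|_\Omega)$. By (\ref{directsum}), $W_0W_0^*$ is the projection onto $\mch(\mu_0)$ and $W_1W_1^*=1$. By (\ref{Eiff}), $zW_i\equiv W_i\psi$ for $i=0,1$.

Extend the function $\varphi_0$ of (\ref{phisplit}) as in (A), and apply Lemma \ref{doi} with $F=\Gamma\cup\{z_j\}$. We obtain $\varphi W_1\equiv W_1w$, and so $\varphi\equiv W_1wW_1^*$ on $L^2(\mu|_\Omega)$. The left side is diagonal with entries $\varphi(z_j)$, and the right side is a contraction. By (C), $\sum(|\varphi(z_j)|-1)^q<\infty$, which is (\ref{LT}). (Diagonal entries are used in the same way in \cite{Hans}.)

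Next extend $\chi$ as in (A), with compact support, and apply Lemma \ref{doi} with $F=\barg$. If $Z$ is multiplication by $\chi$ on $\mch(\mu_0)$, we obtain $ZW_0\equiv W_0(\chi\circ\psi)$. Since $|\chi\circ\psi|=1$ on the unit circle, multiplying each side by its adjoint gives $ZZ^*\equiv1$ on $\mch(\mu_0)$. Also $\|Z^*h\|\leq\|\bar\chi h\|=\|Zh\|\leq\|h\|$, so
\[
0\leq1-Z^*Z\leq1-ZZ^*,
\]
and therefore $1-Z^*Z\in\Sq$. If $Zh=0$, then $h$ vanishes off the point $z_0=\chi^{-1}(0)$, so $(M-z_0)h=0$ and $h=0$. Lemma \ref{mahler} now gives (\ref{Sz}).
\end{proof}

\subsection{Explicit Conditions.}\label{explicit}

If there is no mass inside $G$, both conditions can be read directly from the measure.

\begin{corollary}\label{curve}
Let $G$ be the interior of a $C^2$ Jordan curve $\Gamma$ and suppose $\mu(G)=0$. Let $\mu'$ be the density of $\mu|_\Gamma$ with respect to arc length. Then $M-T\in\Sq$ if and only if (\ref{LT}) holds and
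\[
\int_\Gamma\log\mu'(z)\,|dz|>-\infty.
\]
If the integral diverges, then $M-T$ is not compact.
\end{corollary}

\begin{proof}
Let $\nu=\chi_*\mu_0$, and let $\nu'$ be its density with respect to $\dtpi$. By Szeg\H{o}'s theorem \cite[Chapter 2]{OPUC1}, $\lambda(\cdot;\nu)$ vanishes on $\bbD$ if $\log\nu'$ is not integrable. Otherwise, $\log\lambda(\zeta;\nu)$ is the sum of $\log(1-|\zeta|^2)$ and the Poisson integral of $\log\nu'$. Averaging over circles and using (\ref{invar}), we see that (\ref{Sz}) is equivalent to the integrability of $\log\nu'$, hence of $\log\mu'$. The last statement follows from Lemma \ref{split}.
\end{proof}

For mass inside $G$ there is a sufficient condition of the same form.

\begin{corollary}\label{area}
Let $G$ be the interior of a $C^2$ Jordan curve. Suppose that (\ref{LT}) holds and that $d\mu\geq v\,dA$ on $G$, where $\int_G|\log v|\,\delta^{q-2}dA<\infty$. Then $M-T\in\Sq$.
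\end{corollary}

\begin{proof}
Let $z\in G$ and let $\Delta$ be the disk with center $z$ and radius $\delta(z)/2$. For a polynomial $h$, the value $\log|h(z)|^2$ is at most the mean over $\Delta$ of $\log(|h|^2v)-\log v$. By Jensen's inequality,
\[
\log K(z;\mu_0)\leq\log\frac{1}{A(\Delta)}+\frac{1}{A(\Delta)}\int_\Delta|\log v|\,dA.
\]
Integrating against $\delta^{q-2}dA$ and using Fubini's theorem gives (\ref{Sz}).
\end{proof}

In particular, for area measure on $G$ the difference $M-T$ belongs to $\Sq$ for every $q>1$. The following example shows that Corollary \ref{area} is sharp for every $G$ and every $q$.

\vspace{2mm}

\noindent\textbf{Example.} Let $d\mu=v(\delta)\,dA$ be a probability measure on $G$, where $v$ is positive and non-decreasing on $(0,\infty)$. We claim that
\[
M-T\in\Sq\quad\Longleftrightarrow\quad\int_0^1x^{q-2}\log v(x)\,dx>-\infty.
\]
One implication is Corollary \ref{area}. For the other, let $z\in G$ with $\rho=|\chi(z)|>1/2$, and put $\tau=\mu(\{|\chi|\geq\rho^2\})$. Then $\tau\leq Cv(C\delta(z))$. Let $n\geq0$ be the least integer with $\rho^{4n}\leq\tau$. We have $\|\chi^n\|^2\leq2\tau$ and $|\chi(z)|^{2n}\geq\rho^2\sqrt\tau$, so $\lambda(z;\mu)\leq8\sqrt\tau$. Hence (\ref{Sz}) forces the integral to converge. For the weight $\exp(-\delta^{-\gamma})$ with $\gamma>0$, the criterion is $q>1+\gamma$.

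\section{Application: Summable Errors in Ratio Asymptotics}\label{ratio}

In this section $G$ is the interior of a $C^2$ Jordan curve. In \cite{SimRat}, the identity (\ref{saff}) is mainly used outside the convex hull of the support, where the Cauchy transform of $|p_n|^2d\mu$ cannot vanish. Theorem \ref{main} identifies the limit of this transform, so we can also work inside the convex hull.

\begin{theorem}\label{ratiothm}
Assume (\ref{LT}) and (\ref{Sz}), and let $F$ be a compact subset of $\Omega\setminus\{z_j\}$. There is an $n_0$ such that $p_n$ has no zeros on $F$ for $n\geq n_0$, and
\[
\sum_{n\geq n_0}\,\max_{z\in F}\left|\frac{\varphi(z)p_{n-1}(z)}{p_n(z)}-1\right|^q<\infty.
\]
\end{theorem}

\begin{proof}
The zeros of $p_n$ lie in the convex hull of $\supp(\mu)$. By the maximum principle outside a large circle, we may assume that $F$ is bounded. For finite $z\in\Omega\setminus\{z_j\}$, and with $t$ as the variable in $L^2(\mu)$,
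\begin{align}\label{resolv}
\frac{1}{z-t}W-W\frac{1}{z-\psi}=\frac{1}{z-t}\,E\,\frac{1}{z-\psi}.
\end{align}
The norm of this operator in $\Sq$ is locally bounded in $z$. For $k=0,1$, Cauchy's formula in $\Omega$ gives
\[
\int_0^{2\pi}\frac{e^{-ik\theta}}{z-\psi(e^{i\theta})}\dtpi=\frac{1}{2\pi i}\oint_\Gamma\frac{\varphi'(t)}{\varphi(t)^{k+1}}\frac{dt}{z-t}=\frac{\varphi'(z)}{\varphi(z)^{k+1}}.
\]
Apply (\ref{resolv}) to $w^{n-k}$, take the inner product with $p_n$, and use (\ref{saff}). For $n\geq1$ we find
\begin{align}\label{two}
p_{n-k}(z)\int\frac{\overline{p_n(t)}}{z-t}\,d\mu(t)=\frac{\varphi'(z)}{\varphi(z)^{k+1}}+\epsilon_{n,k}(z),
\end{align}
where $\sum_n|\epsilon_{n,k}(z)|^q$ is locally bounded by (C). The $\epsilon_{n,k}$ are analytic, so the mean value inequality gives $\sum_n\max_F|\epsilon_{n,k}|^q<\infty$. Since $\varphi'$ has no zeros, the case $k=0$ of (\ref{two}) shows that $p_n$ has no zeros on $F$ for large $n$. Dividing the case $k=1$ by the case $k=0$ completes the proof.
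\end{proof}

The measures $|p_n|^2d\mu$ converge at the same rate.

\begin{corollary}\label{weak}
Assume (\ref{LT}) and (\ref{Sz}), and let $\omega$ be the equilibrium measure of $\barg$. For every $f\in C^2(\bbC)$,
\[
\sum_n\left|\int f|p_n|^2\,d\mu-\int f\,d\omega\right|^q<\infty.
\]
\end{corollary}

\begin{proof}
The measure $\omega$ is the image of $\dtpi$ under $\psi$. Apply (C) to (\ref{intertwine}), with the orthonormal sequences $\{w^n\}$ and $\{p_n\}$.
\end{proof}

\section{Application: Lemniscates}\label{lemn}

Let $P$ be a polynomial of degree $m\geq1$ with positive leading coefficient and with no critical points on $\Gamma=\{|P|=1\}$. Then $G=\{|P|<1\}$ is a union of at most $m$ analytic Jordan regions $G_i$ with disjoint closures. Here it is natural to compare $P(M)$ with $S^m$, in analogy with the ``magic formula'' of Damanik, Killip and Simon \cite{DKS}. Simanek \cite{SimLem} studied this comparison at the level of limits along diagonals.

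\begin{theorem}\label{lemnthm}
Let $\mu$ be a finite positive measure with compact and infinite support in $\bbC$. Then $P(M)-S^m\in\Sq$ if and only if (\ref{LT}) and (\ref{Sz}) hold for $G=\{|P|<1\}$. In particular, these conditions with $q=2$ are necessary and sufficient for
\[
\sum_n\|Pp_n-p_{n+m}\|^2_{L^2(\mu)}<\infty.
\]
\end{theorem}

\begin{proof}
Assume (\ref{LT}) and (\ref{Sz}), and put $u=P\circ\eta$. By Lemma \ref{triang}(1), $\mcm_u\equiv P(M)$. On $\Gamma$ we have $\overline P=1/P=f_1\cdots f_m$, where each $f_i$ is the reciprocal of a linear factor of $P$. Lemma \ref{triang}(2) applies to each $f_i$. Using it one factor at a time, we get $\mcm_{\bar u}\equiv U_1\cdots U_m$, where each $U_i$ lowers degrees. As in Section \ref{suff}, this implies
\[
P(M)\equiv(U_1\cdots U_m)^*.
\]
The $(j,k)$ entry of the left side vanishes for $j>k+m$, and that of the right side vanishes for $j<k+m$. By (B), $\mcm_u\equiv P(M)\equiv S^mD$, where $D$ is diagonal with the positive entries $P(M)_{k+m,k}$. Since $\mcm_u$ is an isometry, $D\equiv1$.

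Conversely, assume $P(M)\equiv S^m$. For $|\zeta|\neq1$, the operator $P(M)-\zeta$ is Fredholm. It is a constant times the product of the $m$ commuting operators $M-z$ with $P(z)=\zeta$, so each of these is Fredholm. Each has index at least $-1$, as noted in the proof of Lemma \ref{split}. For $|\zeta|<1$ the indices add up to $-m$, so they all equal $-1$. Thus Lemma \ref{split} applies.

The operator $1-P(M)^*P(M)$ belongs to $\Sq$ and is reduced by (\ref{directsum}). On $L^2(\mu|_\Omega)$ it is diagonal with entries $1-|P(z_j)|^2$, which gives (\ref{LT}). On $\mch(\mu|_{\barg_i})$ it is the compression of multiplication by $1-|P|^2$. If $\chi_i$ maps $G_i$ conformally onto $\bbD$, then $0\leq1-|\chi_i|^2\leq C(1-|P|^2)$ on $\barg_i$. So multiplication by $\chi_i$ is an operator $Z_i$ on $\mch(\mu|_{\barg_i})$ with $1-Z_i^*Z_i\in\Sq$, and it is injective as in Section \ref{nec}. Lemma \ref{mahler} and the inequality $K(z;\mu_0)\leq K(z;\mu|_{\barg_i})$ give (\ref{Sz}).
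\end{proof}

\section{Application: Perturbations of the Measure}\label{stabl}

We return to a single $C^2$ Jordan region $G$. The matrix $M$ depends on $\mu$ in a non-linear way, but $\lambda$ is monotone in $\mu$. Theorem \ref{main} therefore shows that the property $M-T\in\Sq$ survives large changes in the measure, such as the addition of any finite measure on $\barg$.

\begin{corollary}\label{stable}
Suppose $M-T\in\Sq$ for the measure $\mu$. Then the same is true for
\begin{enumerate}
\item $g\,d\mu+d\nu$, whenever $g\in L^1(\mu)$, $\inf g>0$, and $\nu$ is a finite positive measure with compact support that satisfies (\ref{LT}),
\item the Christoffel transform $|z-x|^2d\mu(z)$, for every $x\in\bbC$.
\end{enumerate}
\end{corollary}

\begin{proof}
Both operations preserve (\ref{LT}). In (\ref{Sz}), the function $\lambda(z;\mu_0)$ is replaced by a function that is at least $(\inf g)\lambda(z;\mu_0)$ in the first case and at least $|z-x|^2\lambda(z;\mu_0)$ in the second. Since $\delta(z)^{q-2}\log|z-x|$ is integrable on $G$, condition (\ref{Sz}) is preserved too.
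\end{proof}

In \cite[Section 5]{SimRat}, relative asymptotics for the Christoffel transform at $x$, and for the addition of a point mass at $x$, are obtained under the assumption $|p_n(x)|^2/K_{n-1}(x)\rightarrow0$. Our last result verifies this assumption at every point of $\barg$. For the Nevai class of an interval, the corresponding fact is due to Nevai, Totik and Zhang \cite{NTZ}.

\begin{corollary}\label{nevai}
If (\ref{LT}) and (\ref{Sz}) hold for some $q\in(1,\infty)$, then
\[
\lim_{n\rightarrow\infty}\,\max_{x\in\barg}\frac{|p_n(x)|^2}{K_{n-1}(x)}=0.
\]
\end{corollary}

\begin{proof}
The orthogonal complement of $(z-x)\mcp_{n-1}$ in $\mcp_n$ is spanned by $K_n(\cdot,x)$, so
\[
\frac{|p_n(x)|^2}{K_n(x)}=\dist\big(p_n,(z-x)\mcp_{n-1}\big)^2.
\]
It suffices to show that this distance tends to zero uniformly on $\barg$. Fix $x\in\barg$ and $\epsilon>0$. The function $(\psi(w)-x)/w$ is outer in $\{|w|>1\}$. Indeed, if $x\in G$ it is bounded and bounded away from zero, and if $x=\psi(w_0)\in\Gamma$ it is $1-w_0/w$ times such a function. By Beurling's theorem there is a polynomial $R$ such that $w^{-1}(\psi(w)-x)R(1/w)$ is within $\epsilon$ of $1$ in $L^2(\partial\bbD)$. Put $y_n=w^{n-1}R(1/w)$. Then $Wy_n\in\mcp_{n-1}$ and
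\[
\|(z-x)Wy_n-p_n\|\leq\|(\psi-x)y_n-w^n\|+\|Ey_n\|\leq\epsilon+\|Ey_n\|.
\]
The last term tends to zero because $E$ is compact and $y_n\rightarrow0$ weakly. The same $R$ works, with $2\epsilon$ in place of $\epsilon$, for all points near $x$, and $\barg$ is compact.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BeckStyl} B. Beckermann and N. Stylianopoulos, {\em Bergman orthogonal polynomials and the Grunsky matrix}, Constr. Approx. 47 (2018), 211--235.

\bibitem{BS} M. Sh. Birman and M. Solomyak, {\em Double operator integrals in a Hilbert space}, Integral Equations Operator Theory 47 (2003), 131--168.

\bibitem{DKS} D. Damanik, R. Killip, and B. Simon, {\em Perturbations of orthogonal polynomials with periodic recursion coefficients}, Ann. of Math. 171 (2010), 1931--2010.

\bibitem{Dyn} E. M. Dyn'kin, {\em An operator calculus based on the Cauchy--Green formula}, Zap. Nauchn. Sem. LOMI 30 (1972), 33--39.

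\bibitem{EGST} C. Escribano, A. Giraldo, M. A. Sastre, and E. Torrano, {\em The Hessenberg matrix and the Riemann mapping function}, Adv. Comput. Math. 39 (2013), 525--545.

\bibitem{GK} I. C. Gohberg and M. G. Krein, {\em Theory and Applications of Volterra Operators in Hilbert Space}, American Mathematical Society, Providence, RI, 1970.

\bibitem{Hans} M. Hansmann, {\em An eigenvalue estimate and its application to non-selfadjoint Jacobi and Schr\"odinger operators}, Lett. Math. Phys. 98 (2011), 79--95.

\bibitem{Hubner} L. A. H\"ubner, {\em Asymptotics of weighted Bergman polynomials under finite regularity}, preprint, arXiv:2610.24693.

\bibitem{KS} R. Killip and B. Simon, {\em Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

\bibitem{NVY} F. Nazarov, A. Volberg, and P. Yuditskii, {\em Asymptotics of orthogonal polynomials via the Koosis theorem}, Math. Res. Lett. 13 (2006), 975--983.

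\bibitem{NTZ} P. Nevai, V. Totik, and J. Zhang, {\em Orthogonal polynomials: their growth relative to their sums}, J. Approx. Theory 67 (1991), 215--234.

\bibitem{Pomm} Ch. Pommerenke, {\em Boundary Behaviour of Conformal Maps}, Springer, Berlin, 1992.

\bibitem{Saff} E. B. Saff, {\em Remarks on relative asymptotics for general orthogonal polynomials}, Contemp. Math. 507 (2010), 233--239.

\bibitem{SaffStyl} E. B. Saff and N. Stylianopoulos, {\em Asymptotics for Hessenberg matrices for the Bergman shift operator on Jordan regions}, Complex Anal. Oper. Theory 8 (2014), 1--24.

\bibitem{SimRat} B. Simanek, {\em A new approach to ratio asymptotics for orthogonal polynomials}, J. Spectr. Theory 2 (2012), 373--395.

\bibitem{SimBlob} B. Simanek, {\em Asymptotic properties of extremal polynomials corresponding to measures supported on analytic regions}, J. Approx. Theory 170 (2013), 172--197.

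\bibitem{SimHess} B. Simanek, {\em Ratio asymptotics, Hessenberg matrices, and weak asymptotic measures}, Int. Math. Res. Not. (2014), no. 24, 6798--6823.

\bibitem{SimLem} B. Simanek, {\em The Bergman shift operator on polynomial lemniscates}, Constr. Approx. 41 (2015), 113--131.

\bibitem{OPUC1} B. Simon, {\em Orthogonal Polynomials on the Unit Circle, Part 1: Classical Theory}, American Mathematical Society, Providence, RI, 2005.

\bibitem{Trace} B. Simon, {\em Trace Ideals and Their Applications}, second edition, American Mathematical Society, Providence, RI, 2005.

\bibitem{Widom} H. Widom, {\em Extremal polynomials associated with a system of curves in the complex plane}, Adv. Math. 3 (1969), 127--232.

\bibitem{Yud} P. Yuditskii, {\em Killip--Simon problem and Jacobi flow on GMP matrices}, Adv. Math. 323 (2018), 811--865.

\end{thebibliography}

\end{document}
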